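\documentclass[10pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{conjecture}[theorem]{Conjecture}
\newtheorem{problem}[theorem]{Problem}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\RR}{\mathbb{R}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\kk}{\Bbbk}
\newcommand{\Sym}{\operatorname{Sym}}

\title[A dimension-free criterion for Property $N_p$]{A dimension-free criterion for Property $N_p$ on smooth projective toric varieties}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We give a numerical criterion for Property $N_p$ that applies to every smooth projective toric variety $X$ and does not involve its dimension. A line bundle $L$ satisfies $N_p$ once it has degree at least $(p+1)k$ on the lines of each $\PP^k$ that is a fiber of an extremal contraction. In particular, if $X$ contains no invariant projective plane, degree $p+1$ on the invariant curves is enough. The criterion comes from a bound on the syzygies of an arbitrary lattice polytope in terms of one covering invariant, which we compute for the polytopes in question. We also disprove a conjecture of Song and Wen on the Thomsen stratification.
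\end{abstract}

\maketitle

\section{Introduction}
Let $L$ be an ample, globally generated line bundle on a projective variety $X$. The section ring $R(X,L)=\bigoplus_{j\ge0}H^0(X,L^j)$ is a graded module over $S=\Sym^\bullet H^0(X,L)$. Write $E_\bullet$ for its minimal free resolution.

\begin{definition}
Let $p\ge 0$. The bundle $L$ has Property $N_p$ if $E_0=S$ and $E_i$ is generated in degree $i+1$ for $1\le i\le p$.
\end{definition}

Thus $N_0$ is normal generation, $N_1$ adds that the equations are quadrics, and the later properties ask for linear syzygies. Green \cite{Green} showed that degree $2g+1+p$ suffices on a curve of genus $g$. On a smooth complex $n$-fold, $K_X+(n+2+p)A$ has $N_p$ when $A$ is very ample \cite{EL}, and even when $A$ is ample and globally generated \cite{BL}. Mukai conjectured the same for every ample $A$, but counterexamples have recently appeared \cite{Mukai}.

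On toric varieties the question becomes one about lattice polytopes, and it is well understood for surfaces \cite{Koelman,Schenck}. In dimension $n\ge2$, Hering, Schenck and Smith \cite{HSS} proved $N_p$ for $A^{d}$ when $A$ is ample and $d\ge n-1+p$. Much less is known for line bundles that are not powers. Gubeladze \cite{Gub} obtained $N_0$ when $L$ has degree at least $4n(n+1)$ on all invariant curves, and Haase and Hofmann \cite{HH} halved this bound. The expected statement is the following \cite[\S5]{SWZ}.

\begin{conjecture}[Song--Zhu]\label{conj:SZ}
On a projective toric variety of dimension $n\ge2$, a line bundle of degree at least $n-1+p$ on all invariant curves has Property $N_p$.
\end{conjecture}

Song, Wen and Zhu \cite{SWZ} proved this for simplices when $p=0$. Song and Wen \cite{SW} proved it for all $p$ on smooth varieties satisfying two further conditions, one of which limits the Picard number to $n^2$.

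All of these toric bounds grow with $n$. Singular examples force this, but for smooth varieties the conjectures of Oda \cite{Oda} and B\o gvad predict that ampleness alone gives $N_0$ and $N_1$. Oda's conjecture was recently proved in dimension three \cite{CL}; see \cite{HaHu} for the state of both problems. One would therefore like to know how far the dimension can be removed from the smooth case for every $p$.

We show that it can be replaced by the fiber dimensions of the extremal contractions. Let $X$ be a smooth projective toric variety and $R$ an extremal ray of its cone of curves. The nontrivial fibers of the contraction of $R$ are projective spaces. Let $k_R$ be their dimension and $C_R$ an invariant line in one of them.

\begin{theorem}\label{thm:main}
Let $L$ be a line bundle on a smooth projective toric variety $X$, and let $p\ge0$. If
\[
L\cdot C_R\ \ge\ (p+1)\,k_R\qquad\text{for every extremal ray }R,
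\]
then $L$ has Property $N_p$.
\end{theorem}

There is no assumption on the characteristic, the Picard number or the divisibility of $L$. The theorem is strongest when all $k_R$ equal $1$.

\begin{corollary}\label{cor:flag}
Let $X$ be a smooth projective toric variety, of any dimension, with no invariant subvariety isomorphic to $\PP^2$.
\begin{enumerate}
\item If $L\cdot C\ge p+1$ for all invariant curves $C$, then $L$ has Property $N_p$.
\item If $H\cdot C\ge p+3$ for all invariant curves $C$, then $K_X+H$ has Property $N_p$.
\end{enumerate}
\end{corollary}

Part (1) proves Conjecture \ref{conj:SZ} for these varieties with $n$ replaced by $2$, and the bound in (2) is Green's bound for curves. The class contains the toric varieties of Weyl chambers and all Bott towers, and every smooth projective toric variety has a toric blow-up in it. For a general smooth $X$, Theorem \ref{thm:main} gives Conjecture \ref{conj:SZ} whenever $(p+1)(k_R-1)\le n-2$ for all $R$. We do not prove the conjecture in full; Section \ref{sec:open} explains where the method stops.

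The proof goes through the \emph{covering threshold} of a lattice polytope $P\subset M_\RR$,
\[
\gamma(P)=\min\{t\ge0\mid (P\cap M)+tP=(1+t)P\}.
\]
The case $t=1$ of this equality is the convex normality studied in \cite{Gub,HH}, where it is used to prove $N_0$. We show that the same invariant controls all syzygies, also on singular varieties. Let $K_{i,j}(X,L)$ be the space of minimal generators of $E_i$ in degree $i+j$.

\begin{theorem}\label{thm:cover}
Let $(X,L)$ be the polarized toric variety of a lattice polytope $P$ of positive dimension. Then $K_{i,j}(X,L)=0$ whenever $j-1\ge(i+1)\gamma(P)$. In particular, $L$ has Property $N_p$ if $\gamma(P)\le 1/(p+1)$.
\end{theorem}

The model for this statement is Caucci's theorem \cite{Caucci}, which bounds the syzygies of an abelian variety by the threshold of Jiang and Pareschi \cite{JP}. Our proof is topological: it applies the Leray spectral sequence to a map between symmetric products of polytopes. Theorem \ref{thm:main} then follows from the formula $\gamma(P)=\max_R k_R/(L\cdot C_R)$, valid whenever the right side lies in $(0,1]$ and $L$ is ample (Theorem \ref{thm:gamma}). Its proof combines Reid's toric Mori theory \cite{Reid} with the radial isotropic position of Barthe \cite{Barthe} and Forster \cite{Forster}.

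Examples are collected in \S\ref{sec:examples}. There we also show that the intersection-number condition of \cite{SW}, conjectured there to hold on every smooth proper toric variety, fails on a blow-up of $\PP^4$.

\section{Hypotheses for the Main Theorem}
This section translates the numerical hypothesis of Theorem \ref{thm:main} into a covering property of the polytope, and then gives examples.

We work over an algebraically closed field $\kk$ and follow the notation of \cite{CLS}. Let $M$ and $N$ be dual lattices, and let $X$ be a smooth projective toric variety of positive dimension with fan $\Sigma$ in $N_\RR$. A ray $\rho$ has primitive generator $u_\rho$ and divisor $D_\rho$. For a maximal cone $\sigma$, let $(e_{\sigma,\rho})_{\rho\in\sigma(1)}$ be the basis of $M$ dual to $(u_\rho)_{\rho\in\sigma(1)}$. To an $\RR$-divisor $D=\sum a_\rho D_\rho$ we attach
\[
P_D=\{x\in M_\RR\mid\langle x,u_\rho\rangle\ge-a_\rho\text{ for all }\rho\},\qquad
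m_\sigma(D)=-\sum_{\rho\in\sigma(1)}a_\rho e_{\sigma,\rho}.
\]
If $D$ is nef, every $m_\sigma(D)$ lies in $P_D$. If $D$ is ample, then $P_D$ has normal fan $\Sigma$, and the face belonging to a cone $\tau$ has vertices $m_\sigma(D)$ for $\sigma\supseteq\tau$.

\subsection{Extremal rays and corner parallelepipeds}
We use the following facts from \cite{Reid}; see also \cite{Casagrande}. The cone of curves of $X$ is polyhedral. Hence an $\RR$-divisor is nef (respectively ample) exactly when it is nonnegative (respectively positive) on every $C_R$. For each extremal ray $R$ there is a set $I_R$ of $k_R+1$ rays of $\Sigma$, minimal among the sets contained in no cone, such that
\begin{equation}\label{eq:reid}
D_\rho\cdot C_R=1\quad(\rho\in I_R),\qquad D_\rho\cdot C_R\le0\quad(\rho\notin I_R).
\end{equation}
The curve $C_R$ is a line in an invariant subvariety isomorphic to $\PP^{k_R}$.

\begin{lemma}\label{lem:corner}
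Let $D$ be an invariant $\RR$-divisor with $D\cdot C_R\ge k_R$ for all $R$. For every maximal cone $\sigma$ and all $\theta_\rho\in[0,1]$,
\[
m_\sigma(D)+\sum_{\rho\in\sigma(1)}\theta_\rho e_{\sigma,\rho}\in P_D .
\]
\end{lemma}

\begin{proof}
The point in question is $m_\sigma(D')$ for $D'=D-\sum_{\rho\in\sigma(1)}\theta_\rho D_\rho$. At most $k_R$ elements of $I_R$ belong to $\sigma$, so \eqref{eq:reid} gives $D'\cdot C_R\ge0$. Thus $D'$ is nef, and $m_\sigma(D')\in P_{D'}\subseteq P_D$.
\end{proof}

Smooth lattice polytopes containing these corner parallelepipeds were introduced by Crespo, Pelayo and Santos \cite{CPS}, who call them deeply smooth, in their work on Ewald's conjecture.

\subsection{Averages of lattice parallelepipeds}
The lattice translates of a corner parallelepiped cover space. We need the same property for Minkowski averages of them. For the behavior of covering radii under Minkowski sums of general convex bodies, see \cite{CFK}.

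\begin{lemma}\label{lem:average}
Let $\Lambda$ be a lattice of rank $r$. Let $(e_{s,1},\dots,e_{s,r})$ be finitely many bases of $\Lambda$, and let $\lambda_s\ge0$ have sum $1$. Then every translate in $\Lambda_\RR$ of
\[
\sum_s\lambda_s\sum_{i=1}^r[0,e_{s,i}]
\]
meets $\Lambda$.
\end{lemma}

\begin{proof}
We may assume that $r\ge1$ and $\Lambda=\ZZ^r$. Put $Z_0=\sum_{s,i}\lambda_s[-\frac12e_{s,i},\frac12e_{s,i}]$. It suffices to show that $\Lambda+Z_0=\RR^r$.

Let $f_1,\dots,f_r$ be the standard basis and $f_0=-(f_1+\dots+f_r)$. Fix $0<\varepsilon<1$. Give each $e_{s,i}$ the weight $(1-\varepsilon)\lambda_s$ and each of $f_0,\dots,f_r$ the weight $\varepsilon r/(r+1)$. Below, $e$ runs over this whole family, with repetitions, and $w_e$ is its weight. The weights sum to $r$, so
\[
\Phi(g)=\sum_e w_e\log|ge|-\log|\det g|,\qquad g\in \mathrm{GL}_r(\RR),
\]
is invariant under scaling $g$. As in \cite{Barthe,Forster}, we minimize this function.

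Normalize $g$ by $\max_{0\le i\le r}|gf_i|=1$. Hadamard's inequality gives
\[
\sum_{i=1}^r\log|ge_{s,i}|\ge\log|\det g|,\qquad \sum_{i=0}^r\log|gf_i|\ge\log|\det g|.
\]
For the second inequality, omit an $f_i$ with $|gf_i|=1$; the remaining ones form a basis of $\Lambda$. It follows that
\[
\Phi(g)\ge-\frac{\varepsilon}{r+1}\log|\det g|.
\]
So the normalized matrices in a sublevel set of $\Phi$ have bounded entries and determinants bounded away from zero. Hence $\Phi$ attains its minimum at some $g$.

Differentiating $\Phi((1+cH)g)$ at $c=0$ shows that $\sum_e w_e\,(Hge)\cdot(ge)/|ge|^2=\operatorname{tr}H$ for every matrix $H$. In terms of the inner product $(y,z)=(gy)\cdot(gz)$, this says that
\begin{equation}\label{eq:isotropic}
y=\sum_e w_e\frac{(y,e)}{(e,e)}\,e\qquad\text{for all }y\in\RR^r.
\end{equation}
Given $x\in\RR^r$, take a shortest vector $y$ in $x+\Lambda$ for this inner product. Comparing $y$ with $y\pm e$ gives $|(y,e)|\le\frac12(e,e)$. By \eqref{eq:isotropic},
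\[
x\in\Lambda+Z_0+\varepsilon\sum_{i=0}^r[-\tfrac12f_i,\tfrac12f_i].
\]
Since $\Lambda+Z_0$ is closed and $\varepsilon$ is arbitrary, $x\in\Lambda+Z_0$.
\end{proof}

\subsection{The covering threshold}
For a lattice polytope $P$ and $t\ge0$, consider the equality
\begin{equation}\label{eq:covering}
(P\cap M)+tP=(1+t)P.
\end{equation}
It holds for $t=\dim P$ by Carath\'eodory's theorem. Adding a multiple of $P$ to both sides shows that it persists when $t$ increases. It is a closed condition on $t$, because $P\cap M$ is finite. So $\gamma(P)$ is well defined, and \eqref{eq:covering} holds exactly for $t\ge\gamma(P)$.

\begin{proposition}\label{prop:covering}
Let $D$ be an invariant integral divisor and $D'$ an invariant $\RR$-divisor on $X$. Assume that $D\cdot C_R\ge k_R$ and $D'\cdot C_R\ge k_R$ for all $R$. Then
\[
(P_D\cap M)+P_{D'}=P_{D+D'}.
\]
\end{proposition}

\begin{proof}
The left side is clearly contained in the right. Let $x\in P_{D+D'}$, write $D+D'=\sum b_\rho D_\rho$, and set
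\[
h_\rho=\langle x,u_\rho\rangle+b_\rho\ge0,\qquad J=\{\rho\mid h_\rho<1\}.
\]

\textbf{Step 1: Write $x$ as an average over corners.}
Choose $c\in(0,1)$ larger than every $h_\rho$ with $\rho\in J$, and put
\[
B_c=D+D'-\sum_\rho\min(h_\rho,c)\,D_\rho .
\]
By \eqref{eq:reid}, $B_c\cdot C_R\ge2k_R-c(k_R+1)>0$, so $B_c$ is ample. The point $x$ lies in $P_{B_c}$, and it lies on the facet belonging to $\rho$ exactly when $\rho\in J$. Therefore $J=\tau(1)$ for a cone $\tau$, and $x$ is a convex combination of the points $m_\sigma(B_c)$ with $\sigma\supseteq\tau$. Let $c$ tend to $1$ along a sequence for which the coefficients converge. We obtain
\begin{equation}\label{eq:presentation}
x=\sum_{\sigma\supseteq\tau}\lambda_\sigma\Big(m_\sigma(D)+m_\sigma(D')+\sum_{\rho\in J}h_\rho e_{\sigma,\rho}+\sum_{\rho\in\sigma(1)\setminus J}e_{\sigma,\rho}\Big),
\end{equation}
where the $\lambda_\sigma\ge0$ have sum $1$.

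\textbf{Step 2: Choose the lattice point.}
For each maximal cone $\sigma\supseteq\tau$, the vectors $e_{\sigma,\rho}$ with $\rho\in\sigma(1)\setminus J$ form a basis of $\Lambda=\tau^\perp\cap M$. The points $m_\sigma(D)$ are lattice points in a single translate of $\tau^\perp$. Applying Lemma \ref{lem:average} in that translate, we find $\theta_{\sigma,\rho}\in[0,1]$ such that
\[
a=\sum_{\sigma\supseteq\tau}\lambda_\sigma\Big(m_\sigma(D)+\sum_{\rho\in\sigma(1)\setminus J}\theta_{\sigma,\rho}e_{\sigma,\rho}\Big)
\]
belongs to $M$. By \eqref{eq:presentation},
\[
x-a=\sum_{\sigma\supseteq\tau}\lambda_\sigma\Big(m_\sigma(D')+\sum_{\rho\in J}h_\rho e_{\sigma,\rho}+\sum_{\rho\in\sigma(1)\setminus J}(1-\theta_{\sigma,\rho})e_{\sigma,\rho}\Big).
\]
In both expressions, the coefficients of the $e_{\sigma,\rho}$ inside the parentheses lie in $[0,1]$. Lemma \ref{lem:corner} and convexity now give $a\in P_D$ and $x-a\in P_{D'}$.
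\end{proof}

\begin{theorem}\label{thm:gamma}
Let $L=\mathcal O_X(D)$, with $D$ invariant, satisfy $L\cdot C_R\ge k_R$ for all $R$. Then
\[
\gamma(P_D)=\max_R\frac{k_R}{L\cdot C_R}.
\]
\end{theorem}

\begin{proof}
If $t$ is the number on the right, Proposition \ref{prop:covering} applies to $D$ and $tD$. Hence $\gamma(P_D)\le t$.

For the reverse inequality, fix $R$ and write $k=k_R$ and $\ell=L\cdot C_R$. The invariant $\PP^k$ containing $C_R$ corresponds to a face of $P_D$ that is lattice equivalent to
\[
G=\{(x_0,\dots,x_k)\in\RR_{\ge0}^{k+1}\mid x_0+\dots+x_k=\ell\}.
\]
Equality \eqref{eq:covering} passes to faces, so it suffices to see that it fails for $G$ when $t\ell<k$. Choose $c<1$ with $t\ell<kc$, and take
\[
x=\big((1+t)\ell-kc,\ c,\dots,c\big)\in(1+t)G.
\]
A lattice point $a\in G$ with $x-a\in tG$ would have $a_1=\dots=a_k=0$ and $a_0\le x_0<\ell$, which is impossible.
\end{proof}

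\subsection{Examples}\label{sec:examples}
A simplicial fan is \emph{flag} if every minimal set of rays contained in no cone has two elements. For a smooth projective flag fan, all $k_R$ equal $1$. Flagness is inherited by the fans of invariant subvarieties, so there is no invariant $\PP^2$. The following fans are flag:
\begin{itemize}
\item the fan of Weyl chambers of any root system, with the coweight lattice;
\item the fan of any Bott tower, that is, of an iterated toric $\PP^1$-bundle;
\item the barycentric subdivision of any smooth projective fan, which is again smooth and projective.
\end{itemize}
Iterating the last construction gives unbounded Picard number in each dimension $n\ge2$. Note also that the extremal rays of a product are those of its factors, so taking products does not increase $\max_R k_R$.

Singular examples with small threshold come from Minkowski sums.

\begin{proposition}\label{prop:minkowski}
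For lattice polytopes $P$ and $P'$ we have $\gamma(P+P')\le\max\{\gamma(P),\gamma(P')\}$. In particular, $\gamma\le1/\ell$ for a lattice zonotope whose edges have lattice length at least $\ell$.
\end{proposition}

\begin{proof}
Add the equalities \eqref{eq:covering} for $P$ and $P'$, and use $(P\cap M)+(P'\cap M)\subseteq(P+P')\cap M$. A lattice zonotope is a sum of lattice translates of edges, one for each edge direction, and a segment of lattice length $\ell$ has threshold $1/\ell$.
\end{proof}

Finally we turn to the two conditions of \cite{SW}. A fan is \emph{uniformly unimodular} if every basis of $N_\RR$ made of ray generators is a basis of $N$. The \emph{Thomsen stratification} of $M_\RR/M$ is cut out by the conditions $\langle\theta,u_\rho\rangle\in\ZZ$, and the stratum through $\theta$ carries the class of
\[
d(\theta)=\sum_\rho\lceil\langle\theta,u_\rho\rangle\rceil D_\rho .
\]
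For a uniformly unimodular fan, the intersection-number condition says that $d(\theta)\cdot C$ is at most the dimension of this stratum, for all $\theta$ and all invariant curves $C$ \cite[\S2.3]{SW}. Song and Wen conjecture that their condition always holds \cite[\S4]{SW}.

\begin{proposition}
There is a uniformly unimodular smooth projective toric fourfold on which the intersection-number condition fails.
\end{proposition}

\begin{proof}
Let $u_1,\dots,u_4$ be a basis of $N$ and $u_0=-(u_1+\dots+u_4)$, giving the fan of $\PP^4$. Star subdivide the cone $\langle u_0,u_1,u_2\rangle$ and then the cone $\langle u_0,u_1,u_4\rangle$. This blows up two incident lines in turn, and adds the generators
\[
w=-(u_3+u_4),\qquad w'=-(u_2+u_3).
\]
Up to sign, each generator is a sum of consecutive basis vectors. Interval matrices are totally unimodular, so the fan is uniformly unimodular.

Let $\theta$ take the values $0,-\frac12,\frac12,-\frac12$ on $u_1,\dots,u_4$. Its value on $u_0$ is $\frac12$, and it vanishes on $w$ and $w'$. The generators on which $\theta$ is integral are thus the independent vectors $u_1,w,w'$, so its stratum has dimension $1$. Moreover $d(\theta)=D_{u_0}+D_{u_3}$. The line $C$ belonging to $\langle u_2,u_3,u_4\rangle$ misses both centers. Hence $D_{u_i}\cdot C=1$ for all $i$, and $d(\theta)\cdot C=2>1$.
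\end{proof}

\section{Property $N_p$}
We now prove Theorem \ref{thm:cover} and deduce the main theorem. Until further notice, $P$ is any lattice polytope of positive dimension, $(X,L)$ is its polarized toric variety, and $V=H^0(X,L)$.

The space $K_{i,j}(X,L)$ is the middle homology of the Koszul complex \cite{Green}
\[
\textstyle\bigwedge^{i+1}V\otimes H^0(L^{j-1})\longrightarrow\bigwedge^{i}V\otimes H^0(L^{j})\longrightarrow\bigwedge^{i-1}V\otimes H^0(L^{j+1}).
\]
Property $N_p$ is equivalent to its vanishing for $0\le i\le p$ and $j\ge2$.

Put $d=i+j$. For a subset $F\subseteq P\cap M$, write $s(F)$ for the sum of its elements. Each $m\in dP\cap M$ defines a simplicial complex
\[
\Delta_m=\{F\subseteq P\cap M\ \mid\ |F|\le d,\ m-s(F)\in(d-|F|)P\}.
\]
The weight $m$ part of $\bigwedge^kV\otimes H^0(L^{d-k})$ has a basis indexed by the faces of $\Delta_m$ with $k$ elements, and the Koszul differential is the simplicial boundary. This gives the standard formula (compare \cite{BH})
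\begin{equation}\label{eq:betti}
K_{i,j}(X,L)\cong\bigoplus_{m\in dP\cap M}\widetilde H_{i-1}(\Delta_m;\kk).
\end{equation}
As usual, the empty space has reduced homology and cohomology $\kk$ in degree $-1$.

All spaces below are compact Hausdorff, and cohomology means sheaf cohomology with coefficients in $\kk$. We use three standard facts.

\begin{lemma}\label{lem:top}\
\begin{enumerate}
\item The quotient of a nonempty compact convex set by a finite group of affine symmetries is contractible.
\item Suppose that a space is covered by finitely many closed sets, all of whose nonempty intersections are contractible. Then it has the cohomology of the nerve of the cover.
\item Let $\pi\colon Z\to Y$ be continuous and $Z'\subseteq Z$ closed. If $H^k(\pi^{-1}(y),\pi^{-1}(y)\cap Z')=0$ for all $y$ and all $k<q$, then $H^k(Z,Z')=0$ for $k<q$.
\end{enumerate}
\end{lemma}

\begin{proof}
For (1), contract along straight lines to a fixed point. Part (2) follows from the Mayer--Vietoris spectral sequence of a finite closed cover. For (3), let $\mathcal G$ be the constant sheaf on $Z\setminus Z'$, extended by zero. By proper base change, the stalks of $R^k\pi_*\mathcal G$ are the relative cohomology groups of the fibers. So these sheaves vanish for $k<q$, and the Leray spectral sequence gives $H^k(Z,Z')=H^k(Z,\mathcal G)=0$ in that range.
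\end{proof}

We write $\Sym^kG=G^k/\mathfrak S_k$ for the space of multisets of $k$ points of $G$.

\begin{proof}[Proof of Theorem \ref{thm:cover}]
Put $q=i+1$ and $t=(j-1)/q$. Then $t\ge\gamma(P)$ and $q(1+t)=d$. Fix $m\in dP\cap M$. By \eqref{eq:betti}, we must show that $\widetilde H^{i-1}(\Delta_m)=0$.

Consider the compact convex set
\[
\widetilde Z=\Big\{\big((a_1,b_1),\dots,(a_q,b_q)\big)\in(P\times tP)^q\ \Big|\ \sum_{k=1}^q(a_k+b_k)=m\Big\}.
\]
It contains the point with $a_k=m/d$ and $b_k=tm/d$ for all $k$. The group $\mathfrak S_q$ permutes the pairs, and $Z=\widetilde Z/\mathfrak S_q$ is contractible by Lemma \ref{lem:top}(1). For $a\in P\cap M$, let $Z_a\subseteq Z$ be the closed set where some $a_k$ equals $a$. Let $Z'$ be the union of the $Z_a$.

\textbf{Step 1: Compare $Z'$ with $\Delta_m$.}
For nonempty $F\subseteq P\cap M$, put $Z_F=\bigcap_{a\in F}Z_a$. This set is nonempty exactly when $|F|\le q$ and
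\[
m-s(F)\in(q-|F|)P+qtP=(d-|F|)P.
\]
So the nerve of the cover $(Z_a)$ is the $i$-skeleton of $\Delta_m$.

Suppose that $Z_F$ is nonempty. Move each $b_k$ linearly to the mean of $b_1,\dots,b_q$, keeping the $a_k$ fixed. This homotopy preserves $\widetilde Z$ and commutes with $\mathfrak S_q$. It therefore deformation retracts $Z_F$ onto the subspace where all the $b_k$ have a common value $b$. A point of this subspace consists of $b$ and a multiset of $q$ points of $P$ containing $F$. Adjoining $F$ to a multiset thus gives a continuous bijection, hence a homeomorphism, from
\[
\Big\{(a_1,\dots,a_{q-|F|},b)\in P^{q-|F|}\times tP\ \Big|\ \sum_k a_k+qb=m-s(F)\Big\}\Big/\mathfrak S_{q-|F|}
\]
onto it. So $Z_F$ is contractible. By Lemma \ref{lem:top}(2),
\begin{equation}\label{eq:nerve}
\widetilde H^{i-1}(\Delta_m)\cong\widetilde H^{i-1}(Z')\cong H^i(Z,Z').
\end{equation}

\textbf{Step 2: Describe the fibers of the addition map.}
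Define
\[
\pi\colon Z\longrightarrow\Sym^q\big((1+t)P\big),\qquad \{(a_k,b_k)\}_k\longmapsto\{a_k+b_k\}_k.
\]
Let $y$ be a point of the image, consisting of distinct points $x_1,\dots,x_r$ with multiplicities $q_1,\dots,q_r$. A pair $(a,b)\in P\times tP$ with sum $x_\nu$ is determined by the point $a$ of the convex set
\[
G_\nu=P\cap(x_\nu-tP).
\]
Hence $\pi^{-1}(y)\cong\prod_{\nu=1}^r\Sym^{q_\nu}G_\nu$, which is contractible. Because $t\ge\gamma(P)$, each of the finite sets $A_\nu=G_\nu\cap M$ is nonempty. This is the only use of the hypothesis.

\textbf{Step 3: Compute the relative cohomology of the fibers.}
For $a\in A_\nu$, let $U_{\nu,a}\subseteq\pi^{-1}(y)$ be the closed set where the $\nu$-th multiset contains $a$. These sets cover $\pi^{-1}(y)\cap Z'$. Given subsets $F_\nu\subseteq A_\nu$, consider the intersection of all $U_{\nu,a}$ with $a\in F_\nu$. It is empty if $|F_\nu|>q_\nu$ for some $\nu$. Otherwise it is homeomorphic to the contractible space $\prod_\nu\Sym^{q_\nu-|F_\nu|}G_\nu$. The nerve is therefore the join
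\[
\Gamma_1*\dots*\Gamma_r,\qquad \Gamma_\nu=\{F\subseteq A_\nu\mid |F|\le q_\nu\}.
\]
Since $\Gamma_\nu$ is the $(q_\nu-1)$-skeleton of a nonempty simplex, its reduced cohomology vanishes outside degree $q_\nu-1$. By the K\"unneth formula, that of the join vanishes outside degree
\[
\sum_{\nu=1}^r(q_\nu-1)+(r-1)=q-1.
\]
As the fiber is contractible, $H^k(\pi^{-1}(y),\pi^{-1}(y)\cap Z')=0$ for $k<q$.

Lemma \ref{lem:top}(3) now gives $H^i(Z,Z')=0$, since $i=q-1$. With \eqref{eq:nerve} and \eqref{eq:betti}, this proves that $K_{i,j}(X,L)=0$. If $\gamma(P)\le1/(p+1)$, the vanishing applies to all $i\le p$ and $j\ge2$, so $L$ has Property $N_p$.
\end{proof}

We return to smooth varieties. Theorems \ref{thm:gamma} and \ref{thm:cover} together give a bound for every row of the Betti table.

\begin{theorem}\label{thm:rows}
Let $X$ be a smooth projective toric variety, and let $L$ be a line bundle with $L\cdot C_R\ge k_R$ for every extremal ray $R$. Then $K_{i,j}(X,L)=0$ whenever
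\[
(j-1)\,(L\cdot C_R)\ge(i+1)\,k_R\qquad\text{for all }R.
\]
In particular, $E_i$ is generated in degrees at most $2i+1$.
\end{theorem}

\begin{proof}
The bundle $L$ is ample, so $(X,L)$ is the polarized toric variety of a lattice polytope $P$. By Theorem \ref{thm:gamma}, the displayed inequalities say that $j-1\ge(i+1)\gamma(P)$, and Theorem \ref{thm:cover} applies. They hold for all $j\ge i+2$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
The hypotheses of Theorem \ref{thm:rows} hold for all $i\le p$ and $j\ge2$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:flag}]
An invariant $\PP^k$ with $k\ge2$ contains an invariant $\PP^2$. Hence all $k_R$ equal $1$, and (1) follows from Theorem \ref{thm:main}. Since $K_X=-\sum_\rho D_\rho$, equation \eqref{eq:reid} gives $K_X\cdot C_R\ge-2$. So $(K_X+H)\cdot C_R\ge p+1$, which proves (2).
\end{proof}

Degrees on invariant curves are lattice lengths of edges, and invariant projective spaces are simplex faces. With Proposition \ref{prop:minkowski}, we obtain the following statement about polytopes.

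\begin{corollary}
A lattice polytope has Property $N_p$ in each of the following cases.
\begin{enumerate}
\item It is smooth, and for each $k\ge1$, every face that is a $k$-simplex has edges of lattice length at least $(p+1)k$.
\item It is smooth, has no triangular face, and its edges have lattice length at least $p+1$.
\item It is a Minkowski sum of polytopes as in (1), each smooth in its own affine span. This includes every zonotope whose edges have lattice length at least $p+1$.
\end{enumerate}
\end{corollary}

\section{Open Questions}\label{sec:open}
Two questions remain about the sharpness of these results.

The first concerns large extremal fibers. Theorem \ref{thm:gamma} is an equality, so the factor $k_R$ in Theorem \ref{thm:main} cannot be lowered by a better estimate of $\gamma$. Yet it is wasteful on $\PP^n$, where $\mathcal O(d)$ has Property $N_d$ \cite{Green2}. We ask whether the product can be replaced by a sum.

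\begin{problem}
On a smooth projective toric variety, does $L$ have Property $N_p$ whenever $L\cdot C_R\ge k_R+p$ for all extremal rays $R$?
\end{problem}

Theorem \ref{thm:main} gives a positive answer when all $k_R$ equal $1$, and also when $p=0$. Since $k_R\le n-1$ unless $X=\PP^n$, a positive answer in general would settle the smooth case of Conjecture \ref{conj:SZ}.

The second concerns the constant in Corollary \ref{cor:flag}. Linear growth in $p$ is necessary: on $\PP^1\times\PP^1$, the bundle $\mathcal O(\ell,\ell)$ with $\ell\ge2$ fails $N_p$ for $p>4\ell-3$ \cite{GP}. So the bound $p+1$ is optimal up to a factor of at most $4$.

\begin{problem}
What is the least $\ell(p)$ such that degree at least $\ell(p)$ on all invariant curves implies Property $N_p$ on every smooth projective toric variety with no invariant $\PP^2$?
\end{problem}

B\o gvad's conjecture predicts that $\ell(1)=1$.

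\end{document}
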